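# Entropy dissipation off the shock set: a counterexample, and concentration in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been conjectured that entropy solutions of genuinely nonlinear scalar conservation laws dissipate entropy only on their rectifiable jump set. We disprove this in every space dimension $d\ge2$. The flux can be $C^\infty$ and genuinely nonlinear, or it can have any finite smoothness and satisfy the Lions–Perthame–Tadmor condition. For $d=2$ we prove the conjecture for all $C^\infty$ fluxes satisfying that condition, including the two-dimensional Burgers flux.

## 1. Introduction

Consider $\partial_tu+\operatorname{div}_xF(u)=0$ in an open set $\Omega\subset\mathbb R^{1+d}$. Put $A(k)=(k,F(k))$ and $a=A'$. A function $u$ with values in a compact interval $I$ is an *entropy solution* if $\operatorname{div}A(u)=0$ and
$$m_k:=-\operatorname{div}A(\max(u,k))\ge0\qquad\text{for all }k .$$
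A $C^2$ entropy $\eta$ has dissipation $\int\eta''(k)m_k\,dk$. The dissipation measure and the jump set are
$$\mu=\int m_k\,dk,\qquad J=\Big\{z:\ \limsup_{r\to0}r^{-d}\mu(B_r(z))>0\Big\}.$$
There are two standard nonlinearity conditions, each required for all unit vectors $\omega\in\mathbb R^{1+d}$:

* **(GN)** $|\{k\in I:\omega\cdot a(k)=0\}|=0$.
* **(LPT)** $|\{k\in I:|\omega\cdot a(k)|\le s\}|\le Cs^\lambda$ for all $s>0$, with fixed $C,\lambda>0$.

De Lellis, Otto and Westdickenberg [DOW] proved under (GN) that $J$ is $d$-rectifiable. The *concentration conjecture* asserts that $\mu(\Omega\setminus J)=0$; see [DOW, DR, Si].

**Previous results.** Concentration holds for $BV$ solutions by Vol'pert's chain rule. For $d=1$ it was proved by De Lellis and Rivière [DR] and, for general smooth fluxes, by Bianchini and Marconi [BM]. One-dimensional non-entropic solutions are treated in [M2, AMT]. For $d\ge2$ the best result is Silvestre's [Si]: under (LPT), $u$ is continuous off $J$, and $\mu$ vanishes outside the *closure* of $J$. See also [BBM] for continuous solutions. Ancona, Marconi and Talamini [AMT] record the multidimensional question as open in 2026.

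**Theorem 1.** *Let $d\ge2$ and $\kappa\in\{2,3,\dots,\infty\}$. There are a flux $F\in C^\kappa([0,1];\mathbb R^d)$ and an entropy solution $u$ on $\Omega=(0,1)\times\mathbb R^d$, with values in $[0,1]$, such that:*

1. *$F$ satisfies (GN), and also (LPT) if $\kappa<\infty$;*
2. *$\mu$ gives positive mass to the set of continuity points of $u$. In particular, $\mu(\Omega\setminus J)>0$.*

**Theorem 2.** *Let $d=2$. Suppose that $F\in C^3(\mathbb R;\mathbb R^2)$ satisfies (LPT) on $I$ and that $\det(F'',F''')\neq0$ a.e. in $I$. Then $\mu(\Omega\setminus J)=0$ for every entropy solution with values in $I$. The determinant condition is automatic if $F\in C^\infty$ satisfies (LPT).*

Thus, in two dimensions, $C^\infty$ smoothness together with (LPT) implies concentration. This fails if $C^\infty$ is weakened to any finite $C^\kappa$, or if (LPT) is weakened to (GN). We do not decide the case of $C^\infty$ fluxes satisfying (LPT) when $d\ge3$.

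**Method.** Debussche and Vovelle [DV] studied long-time behaviour by the following argument. Finite total dissipation forces suitable limits of the solution to solve the free transport equation. Nondegeneracy on a narrow band of levels then forces those limits to be constant.

In one step of Theorem 2 (Lemma 6) we run a similar argument at small scales instead of large times. Our finite quantities are the dissipation on $J$ and the dissipation in the $L^1$ contraction between $u$ and its translates. Theorem 1 is reminiscent of the complementary remark in [DV] that a flux with only one direction admits many stationary profiles. We make the flux nearly one-directional on nested bands of levels, and turn that direction by a right angle at each generation.

## 2. Preliminaries

Write $\operatorname{osc}u(z)=\lim_{r\to0}\operatorname{ess\,osc}_{B_r(z)}u$. Continuity at $z$ means $\operatorname{osc}u(z)=0$. The definition of $m_k$ gives
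$$m_k-m_l=\operatorname{div}\int_l^ka(\xi)\mathbf 1_{\{u>\xi\}}\,d\xi.\tag{1}$$
Testing with a cutoff gives
$$\mu(B_r)\le Cr^d\big(\operatorname{ess\,osc}_{B_{2r}}u\big)^2,\tag{2}$$
so continuity points do not belong to $J$. If $A_n\to A$ uniformly, $u_n\to u$ in $L^1_{loc}$ and $k_n\to k$, then $m^n_{k_n}\to m_k$ weakly as measures.

Consider a jump between constants $u^-<u^+$ across a Lipschitz surface, with normal $\nu$ pointing towards $u^+$. It is admissible exactly when $A\cdot\nu$ takes equal values at $u^\pm$ and is no smaller between them. Then $m_k$ has surface density $(A(k)-A(u^-))\cdot\nu$ for $k\in[u^-,u^+]$.

We use Kruzhkov's theory [K]: existence, comparison, and finite speed of propagation in each coordinate direction. The speed is bounded by the corresponding component of $F'$ on an interval containing the values of the solutions. Being an entropy solution is a local property, so solutions that agree on overlaps can be glued.

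## 3. Proof of Theorem 1

We construct a two-dimensional flux $(F_1,F_2)$ and a solution. Set $E=2(2\kappa+1)^2$ if $\kappa<\infty$, and $E=0$ otherwise. For $d>2$ we add the components $F_l(k)=k^{E+l}$, $3\le l\le d$, and take $u$ independent of the extra variables.

### 3.1. The flux

Let $S=0$ on $(-\infty,0]$ and $S=1$ on $[1,\infty)$. On $(0,1)$ let $S'$ be the appropriate multiple of $(z(1-z))^\kappa$ if $\kappa<\infty$, and of $e^{-1/(z(1-z))}$ if $\kappa=\infty$. Let $T$ be the $1$-periodic function equal to $S(1-S)$ on $[0,1]$. Both functions are $C^\kappa$, and
$$0\le S'\le C\sqrt S,\qquad 0\le T(z)\le C\operatorname{dist}(z,\mathbb Z).$$

Put $q=E+d$ and $Q=2q+10$. Let $p_j=2\kappa+2$ if $\kappa<\infty$, and $p_j=j+6$ otherwise. Define
$$\theta_j=2^{-j-8},\qquad h_j=\delta_j^{p_j},\qquad\delta_{j+1}=h_j^Q,\qquad r_j=h_j^4,\qquad H_j=h_j^5 .$$
Here $\delta_0$ is a power of $1/2$, small enough in terms of $d,\kappa$ for the inequalities below. In particular $\delta_j\le\theta_j$.

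At generation $j$ we drop the index and use a hat for generation $j+1$. Thus $h\le\delta^6$ and $\hat h\le h^{60}$. Set $\gamma=\hat h^2$ and $\eta=\hat h^{3p}$; note that $1/\gamma$ is an integer. Let $e_0=(0,1)$, and let $e_{j+1}$ be $e_j$ rotated counterclockwise by $90^\circ$.

The *core* of generation $0$ is $[0,1]$. Divide each core $K$ of generation $j$ into $N\le1/\delta$ *cells* of length $\delta$. This is possible because the parameters are dyadic. On a cell with affine coordinate $\tau\in[0,1]$, set
$$\chi_l=S\big(\theta^{-1}\min(\tau,1-\tau)-l+1\big),\qquad l=1,2,3 .$$
The two intervals on which $\chi_l$ varies are the *ramps of type $l$*. The interval $\theta\le\tau\le1-\theta$ is the *gate* of the cell. The interval $3\theta\le\tau\le1-3\theta$ is a core $\hat K$ of generation $j+1$, called a *child* of $K$.

Let $\mathcal C_j$ be the union of the cores of generation $j$. Then $\mathcal C=\bigcap_j\mathcal C_j$ has measure $\prod_j(1-6\theta_j)>0$.

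On the $i$-th cell of $K$, $1\le i\le N$, define
$$\Psi_j=\big[ih^7\delta(1+\tau)\chi_1+h\chi_2+\hat hT(\chi_3)\big]e_j-\hat h\big[T(\chi_1)\pm\eta T(\chi_2/\gamma)+\chi_3\big]e_{j+1}.$$
The sign is $+$ on the left half of the cell and $-$ on the right half. Put $\Psi_j=0$ outside $\mathcal C_j$, and let
$$R_j=\sum_{l\ge j}\Psi_l,\qquad (F_1,F_2)=R_0 .$$
For $l\le\min(\kappa,p)$ we have $\|\Psi_j^{(l)}\|_\infty\le C_l\delta^{p-2l}$. Hence $F\in C^\kappa$, and
$$|R_j|\le h+h^2,\qquad |R_j'|\le\delta.\tag{3}$$
On $K$ the function $R_0-R_j$ is affine, with some slope $c_K$, $|c_K|\le1$. The child in the $i$-th cell has
$$c_{\hat K}=c_K+ih^7e_j.\tag{4}$$

The *frame of $K$* moves with velocity $c_K$ and has coordinates $x,y$ along $-e_{j+1},e_j$. In this frame the flux on $K$ is $R_j=:(G^x,G^y)$, up to a constant. It vanishes at both ends of $K$, and
$$|G^x|\le HG^y,\qquad |(G^x)'|\le H\qquad\text{on }K.\tag{5}$$
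Indeed, on type 1 ramps $G^y\ge h^8\chi_1$ and $|G^x|\le C\hat h\chi_1$. On gates $G^y\ge h^8-2\hat h$ and $|G^x|\le4\hat h$. Everywhere $|(G^x)'|\le C\hat h\delta^{-2}+\hat\delta$. We also have
$$ih^7\le H,\qquad\text{and}\qquad |(G^y)'|\le Ch^7\delta^{-2}\le H\ \text{ on type 1 ramps}.\tag{6}$$

### 3.2. Nonlinearity of the flux

Write a unit vector as $\omega=(\omega_0,\omega',\omega'')\in\mathbb R\times\mathbb R^2\times\mathbb R^{d-2}$, and put $f=\omega\cdot a$. We use the Remez inequality: if a polynomial $P$ of degree at most $q$ has a coefficient of modulus at least $b$, then
$$|\{k\in[0,1]:|P(k)|\le s\}|\le C(s/b)^{1/q}.$$

**Cores.** The inequality $|\omega'\cdot e_j|\ge|\omega'|/2$ holds for all even $j$ or for all odd $j$. For such $j\ge1$ we claim that
$$|\{k\in\mathcal C_{j+1}:|f(k)|\le\delta_{j+1}\}|\le C\delta_j^{1/2}.\tag{7}$$
By (3), on each $\hat K$ the function $f$ is within $h^Q$ of the polynomial $\omega_0+\omega'\cdot c_{\hat K}+\omega''\cdot(F_3',\dots,F_d')$.

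If $|\omega''|\ge h^8$, the Remez inequality shows that each of the at most $1/h$ cores $\hat K$ contributes at most $Ch^2$.

Otherwise, a contributing core satisfies $|\omega_0+\omega'\cdot c_{\hat K}|\le Ch^8$. This forces $|\omega'|\ge1/2$, hence $|\omega'\cdot e_j|\ge1/4$. By (4), at most one child of each $K$ contributes. The total length is then at most $\delta_j/\delta_{j-1}\le\delta_j^{1/2}$. This proves (7).

**Ramps.** Cut the type 2 ramps at the points where $\chi_2/\gamma$ is an integer. Call the resulting intervals, and the other ramps, *pieces*. Let $z\in[0,1]$ be the argument of $S$ on the ramp. On each piece, up to order and affine terms, $F_1$ and $F_2$ are
$$L(z)S(z)\qquad\text{and}\qquad cT(nS(z)).$$
Here $L$ is affine with no zero in $[0,1]$, $c\ne0$, and $n\in\{1,1/\gamma\}$.

*Case $\kappa=\infty$.* The function $f$ is analytic inside each piece. Suppose it vanishes identically on one. Integrating gives
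$$P+\lambda_1LS+\lambda_2T(nS)=0$$
there, where $P$ is a polynomial, and $\lambda_1=\lambda_2=0$ only if $\omega'=0$. Let $z_0$ be the smaller endpoint of the piece.

If $z_0>0$, the first two terms are analytic at $z_0$ and the third is flat there. Hence $\lambda_2=0$ and $P+\lambda_1LS=0$ on all of $(0,1)$. So in every case the identity holds to the right of $z=0$. Flatness at $0$ gives $P=0$. Since $T(nS)=o(S)$, we get $\lambda_1=0$ and then $\lambda_2=0$.

Thus $\omega'=0$, and $f$ is a nonzero polynomial, a contradiction. So $f$ has only countably many zeros outside $\mathcal C$. Together with (7), this proves (GN).

*Case $\kappa<\infty$.* There are at most $h_{j+1}^{-3}$ pieces of generation at most $j$. On each, $1,F_1',\dots,F_d'$ are polynomials of pairwise distinct degrees: $0$; $2\kappa$ or $2\kappa+1$; $E-1$; and $E+l-1$ for $l\ge3$. Their coefficients have modulus at most $h_{j+1}^{-C}$, and their leading coefficients have modulus at least $h_{j+1}^C$, with $C=C(d,\kappa)$.

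By triangular elimination, $f$ has a coefficient of modulus at least $h_{j+1}^{C'}$. The Remez inequality then gives $C_1\ge1$ such that, for $s\le h_{j+1}^{C_1}$, these pieces contribute at most $Ch_{j+1}$ to $|\{|f|\le s\}|$.

For small $s$, take the largest $j$ of the appropriate parity with $s\le h_{j+1}^{C_1}$. By (7), $|\{|f|\le s\}|\le C\delta_j^{1/2}$. By maximality $s>h_{j+3}^{C_1}$, which is a fixed power of $\delta_j$. This proves (LPT).

### 3.3. A sawtooth solution

Fix a gate $[\alpha_0,\beta_0]$ containing the child $\hat K=[\hat k^-,\hat k^+]$. Keep the axes of $K$, but move with velocity $c_{\hat K}$. Up to a constant, the flux on the gate is $(\hat hX,hY)$, where:

* on type 2 ramps, $Y=\chi_2$ and $X=\pm\eta T(Y/\gamma)$;
* on type 3 ramps, $Y\ge1$ and $0\le X\le1$;
* on $\hat K$, $X=1-D$ with $0\le D\le1+\hat h$ and $|Y-1|\le D/8$, and $X=Y=1$ at $\hat k^\pm$.

The last item follows from (3) and (5) at generation $j+1$.

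Let $M=\lfloor2(1-2\theta)/((2+\theta)\hat h)\rfloor$, so that $1-3\theta\le M\hat h\le1$. For $0\le i\le2M$, let $\alpha_i$ and $\beta_i$ be the points of the left and right type 2 ramps where $Y=i\gamma$. Then $\alpha_i$ increases, $\beta_i$ decreases, $X(\alpha_i)=X(\beta_i)=0$, and $i\gamma\le2\hat h$. We claim that
$$Y-\sigma X\ge i\gamma\quad\text{on }[\alpha_i,\beta_i],\qquad\text{for }-2/\theta\le\sigma\le1-i\gamma.\tag{8}$$
On type 2 ramps this follows from $|X|\le C\eta\gamma^{-1}(Y-i\gamma)$. On type 3 ramps it is immediate. On $\hat K$ it suffices to check the two extreme values of $\sigma$. For $\sigma=1-i\gamma$ we have $Y-\sigma X-i\gamma=Y-1+\sigma D\ge0$. For $\sigma=-2/\theta$, use $Y\ge3/4$ and $X\ge-\hat h$.

Rescale by $x=\hat hr\,\tilde x$ and $y=hr\,\tilde y$. Stationary solutions then correspond to stationary solutions for the flux $(X,Y)$.

Place $M$ consecutive intervals, called *teeth*, each of $\tilde x$-length $2+\theta$, in $\{|x|\le(1-2\theta)r\}$. On tooth $n\in\{0,\dots,M-1\}$, let $s\in[0,2+\theta]$ be the translated $\tilde x$-coordinate. Define two continuous graphs $\tilde y=y_\pm(s)$, both starting at height $0$, and the states outside them, by this table.

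| Range of $s$ | State below $y_-$ | State above $y_+$ | Slope of $y_-$ | Slope of $y_+$ |
|---|---|---|---|---|
| $(0,1)$ | $\alpha_{2n+1}$ | $\beta_{2n}$ | $1-(2n+1)\gamma$ | $1-2n\gamma$ |
| $(1,2)$ | $\alpha_{2n+1}$ | $\beta_{2n+2}$ | $1-(2n+1)\gamma$ | $1-(2n+2)\gamma$ |
| $(2,2+\theta)$ | $\alpha_{2n+2}$ | $\beta_{2n+2}$ | $-\frac2\theta(1-(2n+1)\gamma)$ | same as $y_-$ |

Both graphs return to height $0$. Over $0<s<2$ they enclose a triangular *lens* of thickness $\gamma\min(s,2-s)$. In the lens, put $\hat k^-$ below the middle curve $y_0=(y_-+y_+)/2$ and $\hat k^+$ above it.

To the left of all teeth put $\alpha_0$ below and $\beta_0$ above the line $y=0$. To the right do the same with $\alpha_{2M}$ and $\beta_{2M}$. Call the resulting piecewise constant function $U$.

**$U$ is a stationary entropy solution.** We check each kind of jump.

* On a lens boundary with outer state $\alpha_i$ or $\beta_i$, the slope is $\sigma=1-i\gamma$. So $Y-\sigma X=i\gamma$ at both states, and (8) gives admissibility.
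* On the descending and horizontal segments the states are $\alpha_i,\beta_i$, and (8) applies again.
* The middle curve has slopes $\sigma\in[1-2\hat h,1]$. On $\hat K$ we have $Y-\sigma X-(1-\sigma)=Y-1+\sigma D\ge0$, with equality at $\hat k^\pm$.
* Across the lower vertical jumps, $U$ increases with $x$, and $X\ge0$ between the states. Across the upper ones, $U$ decreases with $x$, and $X\le0$ between the states. In both cases $X=0$ at the states.

**Cutting off the vertical stripes.** All nonvertical jumps lie in $0\le y\le2H$. For $y<0$, $U$ equals a stationary solution $U_-(x)$ with values in $[\alpha_0,\alpha_{2M}]$. On this interval the vertical speed satisfies
$$|hY'|\le Ch\delta^{-2}\sqrt{2\hat h}\le H,$$
because $S'\le C\sqrt S$.

Solve the Cauchy problem with data $U_-$ for $y>-2H$ and $\alpha_0$ for $y<-2H$. For $0<t<1$, the solution equals $U_-$ on $y>-H$ and $\alpha_0$ on $y<-3H$. Use it in place of $U$ on $y<0$. Cut off the upper stripes in the same way at $y=4H$, using $\beta_0$.

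Return to the frame of $K$. By (6), this shifts the picture vertically by at most $H$. We obtain an entropy solution for $0<t<1$, with values in the gate, equal to $\alpha_0$ for $y<-6H$ and to $\beta_0$ for $y>6H$. It contains all $M$ lenses, which move with velocity $c_{\hat K}$ in the original coordinates.

### 3.4. Refining a shock

For a core $K=[k^-,k^+]$, work in its frame. Let $W_g$ equal $k^-$ below the graph $y=g(x)$ and $k^+$ above it. By (5), $W_g$ is a stationary entropy solution whenever $\operatorname{Lip}g\le1/H$.

A *$K$-chamber* of a solution is a square that is fixed in this frame and has the following property. After a translation it is $(-r,r)^2$, and for $0<t<1$ the solution there equals $W_g$, with $g(0)=0$ and $\operatorname{Lip}g\le1/2$.

If $k$ belongs to a child of $K$, the density of $m_k$ on this shock with respect to $dx\,dt$ is $G^y(k)-g'G^x(k)\ge h/2$. Therefore
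$$m_k\big(\text{chamber}\cap\{\tfrac14\le t\le\tfrac34\}\big)\ge hr/2.\tag{9}$$

**Lemma 3.** *An entropy solution can be modified inside a $K$-chamber, keeping its values there in $K$, so that the result is an entropy solution with the following property. For every child $\hat K$, the chamber contains at least $(1-5\theta)hr/(\hat h\hat r)$ $\hat K$-chambers. All the new chambers are disjoint, and their closed squares lie in the old open square.*

*Proof.* The gates and type 1 ramps partition $K$ into $3N$ intervals. For each gate take the solution of §3.3. For each type 1 ramp take the planar Riemann solution with its lower endpoint on $y<0$ and its upper endpoint on $y>0$. By (6), this is constant on each side of the strip $|y|\le H$.

Stack these solutions in increasing order, in disjoint horizontal strips of height $13H$. Since $39NH\le r$, we obtain a solution $V$ with values in $K$, equal to $k^-$ for $y<-r/2$ and to $k^+$ for $y>r/2$.

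Extend $g$ to $\mathbb R$ with the same Lipschitz constant. Let $w$ be the entropy solution with initial data $V(0)$ for $|x|<(1-\theta)r$ and $W_g$ elsewhere. Let $\zeta(x)$ equal $1$ for $|x|\le(1-\theta)r$, equal $0$ for $|x|\ge(1-\theta/2)r$, and be affine in between. The functions
$$g_\pm=(1-\zeta)g\pm\zeta r/2$$
have Lipschitz constant at most $3/\theta\le1/H$. Comparison gives $W_{g_+}\le w\le W_{g_-}$.

Hence $w=W_g$ outside the rectangle $\{|x|\le(1-\theta/2)r,\ |y|\le r/2\}$, and $w$ can be glued into the chamber. By (5), the horizontal speed is at most $H\le\theta r$. So $w=V$ for $|x|<(1-2\theta)r$ and $0<t<1$, and $w$ contains every lens.

In each lens, centre squares of half-side $\hat r$ on the middle curve, over $\theta\le s\le2-\theta$, with $y$-spacing $2\hat r$. In the rescaled coordinates their half-sides are at most $\hat r/(\hat hr)<\gamma\theta/4$. Their centres are at vertical distance at least $\gamma\theta/2$ from the lens boundaries, whose slopes lie in $[0,1]$. So the closed squares lie in the open lens.

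As a graph over the $y$-axis, the middle curve has Lipschitz constant at most $2\hat h/h\le1/2$. The state $\hat k^+$ lies on its $e_{j+1}$ side. Thus these squares are $\hat K$-chambers.

Each lens contains at least $(1-2\theta)hr/\hat r$ of them, and each child has $M\ge(1-3\theta)/\hat h$ lenses. ∎

### 3.5. The limit

Start with the planar shock $u_0=W_0$ for the core $[0,1]$, and choose one chamber. Obtain $u_{j+1}$ from $u_j$ by applying Lemma 3 in every chamber of generation $j$. In a $K$-chamber, all later solutions take values in $K$. Since the lengths of the cores tend to zero, $u_j$ converges uniformly to an entropy solution $u$.

Fix $k\in\mathcal C$, and let $K_j$ be the core of generation $j$ containing $k$. The number $n_j$ of $K_j$-chambers satisfies
$$n_jh_jr_j\ge h_0r_0\prod_l(1-5\theta_l)\ge h_0r_0/2 .$$
Let $Z_j$ be the union of their closures in space-time, restricted to $1/4\le t\le3/4$. These compact sets decrease.

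By (9), the measure $m_k$ of $u_l$ gives mass at least $h_0r_0/4$ to $Z_l$, and hence to $Z_j$ for $j\le l$. Let $l\to\infty$ and then $j\to\infty$. For $u$ we obtain
$$m_k\Big(\bigcap_jZ_j\Big)\ge h_0r_0/4 .$$
Each point of $\bigcap_jZ_j$ lies in an open $K_j$-chamber for every $j$. So $u$ is continuous there, with value $k$.

Integrating over $k\in\mathcal C$ shows that $\mu$ gives mass at least $|\mathcal C|h_0r_0/4$ to the continuity points. By (2), these lie outside $J$. This proves Theorem 1. ∎

## 4. Proof of Theorem 2

The notation of §3 is no longer used. Points $x,y$ now belong to space-time $\mathbb R^3$.

We first justify the last sentence of the theorem. Suppose that $F\in C^\infty$ and that $\det(F'',F''')$ vanishes on a set of positive measure. If $F''$ vanishes on a set of positive measure, it is flat at a density point. Otherwise, there is a density point of the zero set of the determinant at which $F''\ne0$. The derivative of the angle of $F''$ is flat at that point. In either case, some unit vector $e$ makes $e\cdot(F'(k)-F'(k_0))$ flat at an interior point $k_0$. This contradicts (LPT).

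### 4.1. Tools

We use three known results, valid under (LPT). Their constants depend only on the domains, the range of $u$, $\|a\|_{C^1}$, and the constants in (LPT).

* **(R)** There is $s>0$ such that $\|u(\cdot+z)-u\|_{L^1(U)}\le C|z|^s$ for $U\Subset\Omega$ and small $z$. See [LPT], and [Si, §5] for the local form.
* **(S)** There is $\gamma>0$ such that $\|(u-k)^\pm\|_{L^\infty(B_1)}\le C\|(u-k)^\pm\|_{L^1(B_2)}^\gamma$ [Si, Theorem 6.1].
* **(C)** $u$ is continuous at every point outside $J$ [Si, Theorem 1.2].

Let $A_*(k)=(k,k^2/2,k^3/3)$ and $a_*=A_*'$. A *normal solution* is an entropy solution $v$ with $|v|\le1$ whose flux has small *defect* $\|A-A_*\|_{C^3[-1,1]}$. For such a flux and any unit $\omega$, one of $\omega\cdot a$, $\omega\cdot a'$, $\omega\cdot a''$ is uniformly bounded away from zero on $[-1,1]$. So (LPT), (R) and (S) hold uniformly. In particular, normal solutions are precompact in $L^1_{loc}$.

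The next lemma keeps the term that is usually discarded in Kruzhkov's doubling of variables.

**Lemma 4.** *Let $U\Subset\Omega$, and let $\mathcal E$ be an ellipsoid centred at $0$ of small diameter $r$. Then*
$$\int_Um_{u(y)}(y+\mathcal E)\,dy\le C|\mathcal E|r^s .$$

*Proof.* The symmetric function $q(k,l)=A(\max(k,l))-A(\min(k,l))$ satisfies $\operatorname{div}_xq(u(x),k)=-2m_k$. Take cutoffs $0\le\psi,\rho\le1$. Let $\psi\in C_c^\infty(\Omega)$ equal $1$ near $\overline U$. Let $\rho$ be even, supported in $2\mathcal E$, and equal to $1$ on $\mathcal E$.

Put $\phi(x,y)=\psi(\frac{x+y}2)\rho(x-y)$. Testing in each variable and adding gives
$$4\int\!\!\int\phi(x,y)\,dm_{u(y)}(x)\,dy=\iint q(u(x),u(y))\cdot\nabla\psi\Big(\frac{x+y}2\Big)\rho(x-y)\,dx\,dy .$$
By (R), the right side is at most $C|\mathcal E|r^s$. ∎

### 4.2. Shocks persist under approximation

**Lemma 5.** *Let $v_n$ be normal solutions in $B_1$ with defects tending to $0$, and suppose $v_n\to v$ in $L^1_{loc}$. Let $-1\le\alpha_*<\beta_*\le1$. Assume that $v\notin(\alpha_*,\beta_*)$ a.e., that $m_{\alpha_*}=m_{\beta_*}=0$, and that $m_k\ne0$ for some $k\in(\alpha_*,\beta_*)$. Then there is $c>0$ such that $\mu_n(\{\operatorname{osc}v_n\ge c\})\ge c$ for all large $n$.*

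*Proof.* Put $w=\beta_*-\alpha_*$ and $k_0=(\alpha_*+\beta_*)/2$. Constants may depend on $\alpha_*,\beta_*$. Call $(\alpha,\beta)\subset[-1,1]$ *wide* if $\alpha\le k_0-w/4$ and $\beta\ge k_0+w/4$.

**Step 1: an inequality for near-cubics.** Let $A$ have small defect, let $(\alpha,\beta)$ be wide, and set $P(k)=(A(k)-A(\alpha))\cdot p$ with $p\in\mathbb R^3$. Suppose $P\ge-\varepsilon$ on $[\alpha,\beta]$ and $|P(\beta)|\le\varepsilon$. We claim that
$$P(k)\ge c|p|(k-\alpha)^2(\beta-k)^2-C\varepsilon\quad\text{on }[\alpha,\beta].\tag{10}$$
This is the essential use of $d=2$.

Changing $p$ by $O(\varepsilon)$, we may assume $P(\beta)=0$. Then $|p|\le C(|p_2|+|p_3|)$, and
$$P(k)=(k-\alpha)(\beta-k)L(k),\qquad L(k)=-A[\alpha,\beta,k]\cdot p,$$
where the brackets denote a divided difference. In $C^1$, the function $L$ is within a small multiple of $|p|$ of $-p_2/2-p_3(\alpha+\beta+k)/3$. Hence either $|L|\ge c|p|$ throughout $[\alpha,\beta]$, or $|L'|\ge c|p|$ throughout.

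In the first case, either $L\ge c|p|$ or $|p|\le C\varepsilon$, and (10) follows.

In the second case, let $k'$ be the midpoint between $k$ and the endpoint towards which $L$ decreases. Then
$$L(k)\ge L(k')+c|p||k-k'|,\qquad (k-\alpha)(\beta-k)\le2(k'-\alpha)(\beta-k').$$
Also $|k-k'|\ge(k-\alpha)(\beta-k)/4$. Together with $P(k')\ge-C\varepsilon$, these give (10).

**Step 2: exact gaps.** Consider any solution for $A_*$ that avoids $(\alpha_*,\beta_*)$ and has $m_{\alpha_*}=m_{\beta_*}=0$. Let $\chi=\mathbf 1_{\{v>k_0\}}$. By (1),
$$m_k=(A_*(k)-A_*(\alpha_*))\cdot\nabla\chi\qquad\text{for }k\in[\alpha_*,\beta_*].$$
Apply (10), with $\varepsilon=0$ and $k=k_0$, to gradients of mollifications of $\chi$. It follows that $\chi$ is nondecreasing in a fixed open cone of directions around $A_*(k_0)-A_*(\alpha_*)$. (For related monotonicity, see [DOW, Se].)

Choose linear coordinates $(y',y_3)$ in which this cone contains $\{|y'|\le100y_3\}$, and put $\Gamma=\{|y'|<1,\ |y_3|<1\}$. In any cylinder $\Sigma=y+r\Gamma$ contained in the domain, $\{v>k_0\}$ is the region above a $\frac1{100}$-Lipschitz graph.

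For a general normal solution $v$, call $\Sigma$ *balanced* if $\{v>k_0\}$ occupies between $1/4$ and $3/4$ of it. Call $(\alpha,\beta)$ an *$\varepsilon$-gap* on $\Sigma$ if
$$r^{-3}|\{\alpha<v<\beta\}\cap\Sigma|+r^{-2}(m_\alpha+m_\beta)(\Sigma)\le\varepsilon .$$

**Step 3: approximate gaps.** We prove two statements. By scaling, we may take $\Sigma=\Gamma$ in both.

*(a) If a wide interval $(\alpha,\beta)$ is an $\varepsilon$-gap on a balanced cylinder $\Sigma$, then*
$$r^{-2}m_k(\Sigma)\ge c(k-\alpha)^2(\beta-k)^2-C\varepsilon\quad\text{on }[\alpha,\beta].$$

We may assume $\varepsilon$ is small. Outside a set of measure $\varepsilon$, $\chi$ equals a $(2/w)$-Lipschitz function of $v$. By (R), its mollification $g$ at a fixed small scale satisfies $\|g-\chi\|_{L^1(0.99\Gamma)}\le|\Gamma|/100$. Balance and Poincaré's inequality give a point $y\in0.99\Gamma$ with $|\nabla g(y)|\ge c$.

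By (1), the mollification of $m_k$ at $y$ equals $(A(k)-A(\alpha))\cdot\nabla g(y)+O(\varepsilon)$. It lies between $0$ and $Cm_k(\Gamma)$, so it is $O(\varepsilon)$ at $k=\beta$. Now (10) gives (a).

*(b) There is $\varepsilon_*\in(0,w/8)$ with the following property. Suppose that the defect and $|\alpha-\alpha_*|+|\beta-\beta_*|$ are at most $\varepsilon_*$, and that $(\alpha,\beta)$ is an $\varepsilon_*$-gap on a balanced cylinder $\Sigma$. Then $\Sigma$ contains a balanced cylinder with the same axis and size $r/4$.*

Otherwise, take a convergent sequence of counterexamples with $\varepsilon_*\to0$. The limit is as in Step 2. It differs from $k_0$ a.e., so the functions $\chi$ converge in $L^1(\Gamma)$, and $\Gamma$ is balanced for the limit. The limiting graph therefore meets the axis at a height $|y_3|\le0.51$.

The cylinder of size $1/4$ centred there lies in $\Gamma$, and its volume fraction is within $1/100$ of $1/2$. It is balanced for all late terms of the sequence, a contradiction.

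**Step 4: iteration along lines.** Since some $m_k\ne0$, the function $\chi$ of the limit $v$ is not constant. Fix a piece $\{(z,f(z)):z\in D\}$ of its graph, where $D$ is a closed disc, and a neighbourhood $U\Subset B_1$ of this piece. Put $r_i=4^{-i}r_0$ and $\varepsilon_i=r_i^{s/4}$, where $r_0$ is small and independent of $n$. Define
$$T_i(z)=\int_{U\cap\{|y'-z|<r_i\}}m^n_{v_n(y)}(y+2r_i\Gamma)\,dy .$$
Lemma 4 gives $\int_DT_i\le Cr_i^{5+s}$. By Chebyshev's inequality, there is $D_n\subset D$ with $|D_n|\ge|D|/2$ such that
$$T_i(z)\le r_i^5\varepsilon_i^2\qquad\text{for all }i\ge0,\ z\in D_n .\tag{11}$$

Fix $z\in D_n$. Suppose that $\Sigma_i\subset U$ is a cylinder of size $r_i$, with axis over $z$, balanced for $v_n$. Suppose also that it has a $C\varepsilon_i$-gap $(\alpha,\beta)$ within $w/8$ of $(\alpha_*,\beta_*)$. Let $(\alpha_i,\beta_i)$ be the component containing $k_0$ of the open set
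$$\{k:m^n_k(\Sigma_i)>\varepsilon_ir_i^2\}\subset(-1,1).$$
By (a), this component exists, with $\alpha_i\le\alpha+C\sqrt{\varepsilon_i}$ and $\beta_i\ge\beta-C\sqrt{\varepsilon_i}$. So it is wide.

By its definition and (11), it is a $3\varepsilon_i$-gap on $\Sigma_i$. Apply (a) to this new gap at $k=\alpha$ and at $k=\beta$, whenever these lie in it. We obtain
$$|\alpha_i-\alpha|+|\beta_i-\beta|\le C\sqrt{\varepsilon_i}.\tag{12}$$

Start with $\Sigma_0=(z,f(z))+r_0\Gamma$ and $(\alpha,\beta)=(\alpha_*+\varepsilon_0,\beta_*-\varepsilon_0)$. For large $n$, uniformly in $z$, this is a $C\varepsilon_0$-gap on a balanced cylinder. This follows from (1) for $v$, tested with a cutoff, and from $v_n\to v$ in $L^1(U)$.

Given $\Sigma_i$ and $(\alpha_i,\beta_i)$, statement (b) provides $\Sigma_{i+1}\subset\Sigma_i$. On it, $(\alpha_i,\beta_i)$ is a $C\varepsilon_{i+1}$-gap, with $C$ independent of $i$. By (12), the endpoints stay within $C\sum_i\sqrt{\varepsilon_i}$ of $\alpha_*,\beta_*$. This is less than $\varepsilon_*$ for small $r_0$, so the iteration continues indefinitely.

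The cylinders shrink to a point over $z$. Balance and the gap property give $\operatorname{osc}v_n\ge w/2$ at that point. Integrating (a) in $k$ gives $\mu_n(\Sigma_i)\ge cr_i^2$.

Let $O\Subset B_1$ be any open set containing $\overline U\cap\{\operatorname{osc}v_n\ge w/2\}$. Project $\mu_n|_O$ to the $y'$-plane. For every $z\in D_n$ and all large $i$, the projection gives mass at least $cr_i^2$ to the disc of radius $r_i$ about $z$. Differentiation of measures gives $\mu_n(O)\ge c|D_n|$. Outer regularity completes the proof. ∎

### 4.3. The free transport alternative

Let $D_\Lambda=\operatorname{diag}(1,\Lambda^{-1},\Lambda^{-2})$.

**Lemma 6.** *There is an absolute constant $\tau>0$ such that, for each $\Lambda\ge1$, the following holds with some $c=c(\Lambda)>0$. Let $v$ be a normal solution in $B_2$ with defect at most $c$. Suppose that $v$ is continuous at $0$, that $v(0)=0$, and that $\|v\|_{L^\infty(\tau D_\Lambda B_1)}>1/\Lambda$. Then*
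$$\int_{B_1}m_{v(y)}(B_1)\,dy+\mu\big(B_1\cap\{\operatorname{osc}v\ge c\}\big)\ge c .$$

*Proof.* Otherwise, take counterexamples $v_n$ with $c=1/n$, converging a.e. to a solution $v$ for $A_*$. Lower semicontinuity and Fatou's lemma show that, a.e. in $B_1$, $v$ takes values in the closed set
$$\mathcal N=\{k\in[-1,1]:m_k(B_1)=0\}.$$
This set contains $\pm1$. If $\mathcal N\ne[-1,1]$, Lemma 5 applied to a complementary interval gives a contradiction.

Hence $\mathcal N=[-1,1]$. Differentiating (1) from the right gives the free transport equation
$$a_*(k)\cdot\nabla\mathbf 1_{\{v>k\}}=0\quad\text{in }B_1,\qquad |k|<1 .$$
The function $\tilde v(y)=\Lambda v(D_\Lambda y)$ satisfies the same equations.

The vectors $a_*(3/4)$, $a_*(1/2)$, $a_*(1/4)$ form a basis. For small $\tau$, any two points of $B_{2\tau}$ are therefore joined within $B_1$ by three segments in these directions, in this order. (A similar chain is used in [M1].) Transport along the segments gives
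$$\mathbf 1_{\{\tilde v(y)>3/4\}}\le\mathbf 1_{\{\tilde v(x)>1/4\}}\qquad\text{for a.e. }(x,y)\in B_{2\tau}\times B_{2\tau}.$$
So either $\tilde v\le3/4$ a.e. in $B_{2\tau}$, or $\tilde v>1/4$ a.e. there. By (S), the second option contradicts $v_n(0)=0$. The same argument with negative levels gives $\tilde v\ge-3/4$.

By (S) again, $|v_n|\le1/\Lambda$ on $\tau D_\Lambda B_1$ for large $n$. This contradicts the hypothesis. ∎

### 4.4. Summing over scales

By (C), it suffices to show that the continuity points form a $\mu$-null set.

The measure $m_k$ vanishes near every continuity point $x$ with $u(x)\ne k$. Thus the continuity points at which $\det(F'',F''')(u(x))=0$ are $m_k$-null for a.e. $k$, and hence $\mu$-null. Localizing near the other points, we may assume that $a,a',a''$ are linearly independent on a compact interval containing the range of $u$ in its interior.

Let $\mathcal G$ be the set of continuity points in a fixed compact subset of $\Omega$. We show that $\mu(\mathcal G)=0$.

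**Rescaling.** We use the two-parameter scaling of [Si]. Let $L_{k,\eta}$ be the matrix with columns $a(k)$, $\eta a'(k)$, $\eta^2a''(k)/2$. For $x\in\mathcal G$ and $k=u(x)$, put
$$Q(x,r,\eta)=x+rL_{k,\eta}B_1,\qquad v(y)=\frac{u(x+rL_{k,\eta}y)-k}{\eta}.$$
Then $v$ is an entropy solution for the flux $\xi\mapsto\eta^{-1}L_{k,\eta}^{-1}(A(k+\eta\xi)-A(k))$. Its defect tends to $0$ with $\eta$, uniformly in $k$. Passing from $v$ back to $u$ multiplies the measures $m$ by $\eta r^2|\det L_{k,\eta}|$, and $\mu$ by $\eta^2r^2|\det L_{k,\eta}|$.

Taylor's formula also gives a constant $C_0$ such that, for small $\eta$,
$$1+\|L_{k,\eta}^{-1}L_{k',\eta}\|\le C_0\qquad\text{whenever }|k-k'|\le2\eta .\tag{13}$$

**Covering.** Fix a small $\bar r>0$. Let $\rho(x,\eta)$ be the largest dyadic $r\le\bar r$ such that $|u-u(x)|\le\eta$ a.e. in $Q(x,r,\eta)$. It exists by continuity at $x$. If two such ellipsoids meet, their central values differ by at most $2\eta$, so (13) applies.

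Given $E\subset\mathcal G$, Vitali selection by decreasing radius therefore gives points $x_i\in E$, with $\rho_i=\rho(x_i,\eta)$, such that:

* the ellipsoids $Q_i=Q(x_i,\rho_i/(2C_0),\eta)$ are disjoint;
* the ellipsoids $Q(x_i,\rho_i/2,\eta)$ cover $E$.

Applying (2) after rescaling gives, in the sense of outer measure,
$$\mu(E)\le C\sum_i\eta^2|Q_i|/\rho_i .\tag{14}$$

**Choice of scales.** Fix $\Lambda>1$ with $4C_0\Lambda^{-1/2}\le\tau$. From now on $\eta$ ranges over the small powers of $1/\Lambda$.

By (14), $\mu(\{\rho(\cdot,\eta)\ge\eta\})\le C\eta$. By the Borel–Cantelli lemma, $\mu$-a.e. $x\in\mathcal G$ satisfies $\rho(x,\eta)<\eta$ for all small $\eta$. Every such $x$ belongs to infinitely many of the sets
$$E_\eta=\{x\in\mathcal G:\ \rho(x,\eta)<\eta,\ \ \rho(x,\eta/\Lambda)\le\Lambda^{-1/2}\rho(x,\eta)\}.$$
Otherwise we would have $\rho(x,\eta)\ge c_x\sqrt\eta$ for all small $\eta$. By Borel–Cantelli again, it remains to prove that $\sum_\eta\mu(E_\eta)<\infty$.

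**Summation.** Apply the covering to $E_\eta$, and rescale each $Q_i$ to $B_1$. By maximality of $\rho(x_i,\eta/\Lambda)$, the rescaled solution exceeds $1/\Lambda$ in modulus on a subset of $4C_0\Lambda^{-1/2}D_\Lambda B_1$ of positive measure. So Lemma 6 applies. Scaling back, and using $\operatorname{osc}u\le2\eta$ in $Q_i$, we get
$$\frac{\eta^2|Q_i|}{\rho_i}\le\frac{C\eta}{|Q_i|}\int_{Q_i}m_{u(y)}(Q_i)\,dy+C\mu\big(Q_i\cap\{c\eta\le\operatorname{osc}u\le2\eta\}\big).\tag{15}$$

Divide the range of $u$ into $O(1/\eta)$ intervals of length $\eta$. Group the $Q_i$ by the interval containing $u(x_i)$ and by the dyadic value $\rho=\rho_i<\eta$.

By (13), each group has a single ellipsoid $\mathcal E$ of diameter at most $C\rho$ such that $|\mathcal E|\le C|Q_i|$ and $Q_i\subset y+\mathcal E$ for all $y\in Q_i$. By Lemma 4 and disjointness, the first terms on the right of (15) sum to at most $C\eta\rho^s$ over the group. Summing over the groups and using (14),
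$$\mu(E_\eta)\le C\eta^s+C\mu\big(U\cap\{c\eta\le\operatorname{osc}u\le2\eta\}\big)$$
for a fixed $U\Subset\Omega$.

As $\eta$ runs through the powers of $1/\Lambda$, the sets on the right have bounded overlap. Since $\mu(U)<\infty$, the series $\sum_\eta\mu(E_\eta)$ converges. Hence $\mu(\mathcal G)=0$, which proves Theorem 2. ∎
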